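\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\rE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\ssc}{\mathsf{c}}
\newcommand{\sm}{\mathsf{m}}
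\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title[the tenfold way]{The tenfold way for polynomials\\ in real random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the local spectral statistics of an irreducible non-commutative polynomial in real Wigner matrices at every point where the limiting density is positive and finite. The limit is that of one of the ten Altland--Zirnbauer classes, and the class is decided by two signs which are computed from the polynomial by linear algebra. This gives the law of the least singular value, and scalar polynomials in GOE matrices with GSE statistics. We also give a closed formula for the real infinitesimal law of a polynomial in GOE matrices, and show that its atom at such a point is half of one of the two signs.
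\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Wigner observed two things about large random matrices. The eigenvalues fill out a deterministic density, and the spacings between them seem to depend on nothing but symmetry. Voiculescu \cite{voi} extended the first observation to several matrices. If $p$ is a self-adjoint non-commutative polynomial and $X=(X_1,\dots,X_d)$ are independent $N\times N$ Gaussian matrices, then the eigenvalue distribution of $p(X)$ converges to the law $\mu$ of $p$ in free semicircular variables. This paper concerns the second observation, for polynomials in real matrices.

The law $\mu$ is the same for real and for complex matrices. A difference first appears in the second term of
\[
\rE\Tr f(p(X))=N\mu(f)+\mu'(f)+o(1),
\]
which is called the infinitesimal law. For GOE matrices it was studied by Schultz \cite{sch} and Mingo \cite{m}, and the analogous term is central to the approach to strong convergence of Chen, Garza-Vargas, Tropp, and van Handel \cite{cgth}. C\'ebron and Mingo \cite{cm} found the rule, real infinitesimal freeness, which gives the moments of $\mu'$ for orthogonally invariant ensembles. It differs from the complex rule by terms containing transposes, and these come from an integration by parts.

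For a fixed $f$ the transposed terms are of relative size $1/N$. At the scale of the eigenvalue spacing they are as large as all the others, so they ought to decide which local statistics we see. Dyson \cite{dy} listed three possibilities. Altland and Zirnbauer \cite{az} completed the list to ten, the other seven being visible only near a point about which the spectrum is symmetric. We may therefore ask to which class a given polynomial belongs at a given point, and whether it really has the statistics of that class.

Let us recall what is known. Universality was proved for certain polynomials close to linear ones by Figalli and Guionnet \cite{fg}, and for free sums by Che and Landon \cite{cl}. Erd\H os, Kr\"uger, and Nemish \cite{ekn} proved a local law for polynomials under a stability hypothesis. Bourgade and Huang \cite{bh} showed that the sine processes are characterized by their loop equations. Using this, Guionnet, Huang, and Wang \cite{ghw} recently proved that a non-composite self-adjoint polynomial in Wigner matrices has, at all but finitely many bulk energies, GOE statistics in the real symmetric case and GUE statistics in the complex Hermitian case. These are the classes AI and A below, and \cite{ghw} is the closest work to ours. For the least singular value, the law found by Edelman \cite{ed} is known to be universal for matrices with independent entries, by Tao and Vu \cite{tv}, and for sparse matrices, by Che and Lopatto \cite{clo}.

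The main result of this paper, Theorem \ref{thm:main}, answers the question for irreducible polynomials with complex coefficients, at every point where the density is positive and finite, with no further exceptional set. We attach to the polynomial two indices $\st,\ssc\in\{0,1,-1\}$, which compare its linearization with the transposed linearization. They determine one of the ten classes, and the eigenvalues (or the small singular values, if the polynomial is not self-adjoint) converge to the point process of that class. With matrix coefficients all ten classes occur. The symmetry need not be visible in the polynomial. For example, in four GOE matrices the scalar polynomial
\[
qq^*,\qquad q=[x_1,x_2]+i[x_3,x_4],
\]
has GSE statistics. Our second result, Theorem \ref{thm:inf}, writes the Cauchy transform of $\mu'$ as the logarithmic derivative of a ratio of two determinants, and shows that $\mu'$ has an atom of mass $\ssc/2$ at the point in question. So the infinitesimal law, which is computed from moments alone, detects a symmetry which alters only a bounded number of eigenvalues appreciably. We do not treat reducible polynomials, or points at which the density vanishes or is unbounded.

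As in \cite{ghw}, we pass from an estimate on two resolvents to the equidistribution of eigenvectors, and from there to loop equations. The local law is proved by the method of He, Knowles, and Rosenthal \cite{hkr}, and the self-improving estimate for eigenvectors is in the spirit of Cipolloni, Erd\H os, and Schr\"oder \cite{ces}. The exchange of one spectral parameter for another is a form of the mean-field reduction of Bourgade, Erd\H os, Yau, and Yin \cite{beyy}. For Dyson's three classes we conclude with \cite{bh}. For the other seven we need a uniqueness theorem at a hard edge, which we prove by a monotonicity argument.

In detail, in \textbf{\S\ref{sec:pencils}} we review linear pencils and construct an irreducible linearization. In \textbf{\S\ref{sec:classes}} we define the indices and state Theorem \ref{thm:main}. In \textbf{\S\ref{sec:dyson}} we relate the symmetries of a pencil to its Dyson equation. In \textbf{\S\ref{sec:ibp}} we record the formula for integration by parts, and in \textbf{\S\ref{sec:inf}} we use it to compute the real infinitesimal law. In \textbf{\S\ref{sec:examples}} we work out some small examples. In \textbf{\S\ref{sec:outline}} we reduce Theorem \ref{thm:main} to three propositions, which are proved in \textbf{\S\ref{sec:first}}, \textbf{\S\ref{sec:second}}, and \textbf{\S\ref{sec:third}}.

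\section{Linear Pencils}\label{sec:pencils}

Let $\cP=\bC\langle x_1,\dots,x_d\rangle$, with $x_j^*=x_j$. A non-constant $q\in\cP$ is \textit{irreducible} if it is not a product of two non-constant polynomials. A \textit{pencil} of size $n$ is a non-constant matrix $Y=Y_0+\sum_{j\ge1}Y_jx_j$ with $Y_j\in M_n(\bC)$. For a subspace $U\subseteq\bC^n$ we write $YU=\sum_{j\ge0}Y_jU$.

\begin{definition}
The pencil $Y$ is \textit{irreducible} if $\dim YU>\dim U$ for every subspace $U$ other than $0$ and $\bC^n$. A \textit{morphism} from $Y'$ to $Y$ is a pair of constant matrices $(S,\tilde S)$ with $YS=\tilde SY'$. Two pencils are \textit{equivalent} if there is a morphism with $S$ and $\tilde S$ invertible.
\end{definition}

If $Y$ is irreducible then $Y\bC^n=\bC^n$, and by passing to orthogonal complements we see that $Y^*$ is irreducible.

\begin{lemma}\label{lem:schur}
A non-zero morphism between irreducible pencils is an equivalence. If the two pencils are equal then $S=\tilde S$ is a scalar.
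\end{lemma}

\begin{proof}
We have $Y'\ker S\subseteq\ker\tilde S$ and $Y\ran S\subseteq\ran\tilde S$. Hence $\dim\ker S\le\dim\ker\tilde S$ and $\dim\ran S\le\dim\ran\tilde S$. Adding these shows that both are equalities, so each of $\ker S$ and $\ran S$ is zero or the whole space. This proves the first claim. For the second, subtract an eigenvalue of $S$ from $S$ and $\tilde S$.
\end{proof}

We say that $Y=\left[\begin{smallmatrix}Y_{11}&Y_{12}\\Y_{21}&\hat Y\end{smallmatrix}\right]$ \textit{linearizes} the square matrix $q$ over $\cP$ if $\hat Y$ has an inverse with entries in $\cP$ and $q=Y_{11}-Y_{12}\hat Y^{-1}Y_{21}$. The block $\hat Y$ may be empty, so a pencil linearizes itself. The next proposition is a version of the minimal linearization (compare \cite{ekn,hkv}).

\begin{proposition}\label{prop:lin}
Every non-constant $q\in\cP$ has a linearization $Y$ which is Hermitian if $q=q^*$ and is irreducible if $q$ is irreducible.
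\end{proposition}

\begin{proof}
For a word $w$ let $\partial_jw=\sum_{w=w'x_jw''}w'\otimes w''$ and $\Delta w=\sum_{w=w'w''}w'\otimes w''$, and extend these linearly. Let $\cU,\cV\subset\cP$ be the smallest subspaces such that $\partial_jq\in\cU\otimes\cV$ for all $j$. Let $R_j$ delete an initial $x_j$ from a word, and send all other words to $0$. Then $\cV$ is spanned by the images of $q$ under non-empty products of the $R_j$. So $\cV$ is invariant under the $R_j$ and contains $1$, and in the same way $1\in\cU$. Choose bases $(u_k)$ and $(v_l)$ with $u_1=v_1=1$, the other elements having no constant term. We have $\Delta q-1\otimes q\in\cP\otimes\cV$ and $\Delta q-q\otimes1\in\cU\otimes\cP$, so we may define matrices $Y_j$ by
\[
\partial_jq=\sum_{k,l}(Y_j)_{kl}\,u_k\otimes v_l,\qquad
q\otimes1+1\otimes q-\Delta q=\sum_{k,l}(Y_0)_{kl}\,u_k\otimes v_l .
\]
By minimality, $Y_1,\dots,Y_d$ have no common null vector on either side. If $q=q^*$ we take $u_k=v_k^*$, and all the $Y_j$ are Hermitian.

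Since $\sum_j(1\otimes x_j)\partial_jq=\Delta q-q\otimes1$, the column $v=(v_l)$ satisfies $Yv=e_1q$. Taking constant terms shows that the first column of $Y_0$ vanishes below its top entry. Write $R_jv=B_jv$ with $B_j$ a constant matrix. Applying $R_j$ to $Yv=e_1q$, we see that the rows of $Y_j$ after the first are $-\hat Y_0$ times those of $B_j$; here a hat means that the first row and column are deleted. So $\hat Y_0$ has no left null vector. Hence $\dim\cU\le\dim\cV$, and by symmetry the dimensions are equal. Now $\hat Y=\hat Y_0(1-\sum_j\hat B_jx_j)$. The $\hat B_j$ describe the action of the $R_j$ on $\cV/\bC1$, so they are jointly nilpotent and $\hat Y$ is invertible over $\cP$. Finally $Yv=e_1q$ and $v_1=1$ show that $Y$ linearizes $q$.

Suppose that $Y$ is not irreducible. Then it is equivalent to
\[
\begin{bmatrix}Y'&*\\0&Y''\end{bmatrix}=\begin{bmatrix}1&0\\0&Y''\end{bmatrix}\begin{bmatrix}Y'&*\\0&1\end{bmatrix}
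\]
with $Y'$ and $Y''$ square. We obtain $Y$ from $q\oplus1$ by multiplying on both sides by invertible matrices over $\cP$. By Cohn's theory \cite[\S3.2]{cohn}, if $q$ is irreducible then in any factorization of such a matrix into two square matrices one factor is invertible. If $Y'$ is invertible over $\cP$, the geometric series for its inverse terminates. Then the matrices $(Y_0')^{-1}Y_j'$, $j\ge1$, are jointly nilpotent and have a common null vector, and so do $Y_1,\dots,Y_d$. If $Y''$ is invertible we get a common left null vector in the same way. Both are impossible, so $q$ is not irreducible.
\end{proof}

\section{The Ten Classes}\label{sec:classes}

\begin{definition}
Fix signs $\epsilon_1,\dots,\epsilon_d$. A \textit{real Wigner family} is, for each $N$, a tuple $X=(X_1,\dots,X_d)$ of Hermitian random matrices $X_j=(X^j_{ab})$ of size $N$ such that
\begin{enumerate}
\item $\overline{X_j}=\epsilon_jX_j$;
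\item the vectors $\xi_{ab}=(X^j_{ab})_j$, $a\le b$, are independent and centred, and each moment of $\sqrt N|\xi_{ab}|$ is bounded uniformly in $a,b,N$;
\item $\rE X^j_{ab}X^k_{ba}=\delta_{jk}/N$ for $a\ne b$.
\end{enumerate}
It is \textit{Gaussian} if the entries are jointly Gaussian and $\rE X^j_{aa}X^k_{aa}=\delta_{jk}(1+\epsilon_j)/N$.
\end{definition}

So $X_j$ is real symmetric, or $i$ times a real antisymmetric matrix, and a Gaussian family with all $\epsilon_j=1$ consists of independent GOE matrices. With $(\epsilon_1,\epsilon_2)=(1,-1)$, a complex Wigner matrix is $(X_1+X_2)/\sqrt2$ and a real matrix with independent entries is $(X_1+iX_2)/\sqrt2$, so these are included.

For a matrix $q$ over $\cP$ let $\bar q$ be obtained by conjugating the coefficients and replacing $x_j$ by $\epsilon_jx_j$. Then $\bar q(X)=\overline{q(X)}$, which for self-adjoint $q$ is the transpose of $q(X)$.

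\begin{notation}\label{not:setting}
Let $Y$ be an irreducible pencil which linearizes $q$. We consider two cases.
\begin{itemize}
\item \textit{The plain case:} $Y=Y^*$. We put $L=Y$, $P=q$, and $\Gamma=0$.
\item \textit{The chiral case:} $Y$ is not equivalent to $Y^*$. We put
\[
L=\begin{bmatrix}0&Y\\Y^*&0\end{bmatrix},\qquad P=\begin{bmatrix}0&q\\q^*&0\end{bmatrix},\qquad\Gamma=\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
\]
\end{itemize}
In both cases $L$ is a Hermitian pencil which linearizes $P$ (after a reordering of coordinates), and $n$ is its size. Let $\fs$ be a free family of $d$ standard semicircular operators, with trace $\tau$, and let $\mu$ be the spectral measure of $P(\fs)$ with respect to $\Tr\otimes\tau$. We say that $0$ is a \textit{bulk point} if $\mu([-\varepsilon,\varepsilon])/\varepsilon$ stays between two positive constants as $\varepsilon\to0$. We shall see that $\mu$ then has a density which is continuous at $0$. Its value there is denoted by $\rho$.
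\end{notation}

In the chiral case the eigenvalues of $P(X)$ are the singular values of $q(X)$, taken with both signs. The singular values in the remaining case, when $Y$ is equivalent to $Y^*$, are treated in Remark \ref{rem:remaining}.

\begin{definition}
If there is an invertible $S\in M_n(\bC)$ with $S^*LS=\bar L$, let $\st$ be the sign of $\Tr(S\bar S)$. Otherwise let $\st=0$. Define $\ssc$ in the same way from the equation $S^*LS=-\bar L$.
\end{definition}

Proposition \ref{prop:sym} shows that the signs do not depend on the choice of $S$, and that only the ten combinations in Table \ref{tab} are possible. We put $\beta=1,2,4$ when $\st=1,0,-1$ respectively. We put $\sm=2$ when $\beta=4$, and $\sm=1$ otherwise. The last column of the table gives the standard Gaussian model of each class. In it, $x_k$ and $x_k'$ denote variables with $\epsilon=1$ and $\epsilon=-1$, and the sums run over the three Pauli matrices $\sigma_k$.

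\begin{table}[h]
\begin{tabular}{l|l|r|r|c|c|l}
class&case&$\st$&$\ssc$&$\beta$&$\alpha$&a pencil $Y$ in the class\\\hline
A&plain&$0$&$0$&2&&$x_0+x_0'$\\
AI&plain&$1$&$0$&1&&$x_0$\\
AII&plain&$-1$&$0$&4&&$x_0+\sum x_k'\sigma_k$\\
D&plain&$0$&$1$&2&0 or 2&$x_0'$\\
C&plain&$0$&$-1$&2&2&$x_0'+\sum x_k\sigma_k$\\
AIII&chiral&$0$&$0$&2&1&$x_0+x_0'+i(x_1+x_1')$\\
BDI&chiral&$1$&$1$&1&0&$x_0+ix_0'$\\
CI&chiral&$1$&$-1$&1&1&$x_0+ix_1$\\
DIII&chiral&$-1$&$1$&4&1 or 5&$x_0'+ix_1'$\\
CII&chiral&$-1$&$-1$&4&3&$x_0+ix_0'+i\sum(x_k+ix_k')\sigma_k$
\end{tabular}
\medskip
\caption{The ten classes.}\label{tab}
\end{table}

Let $\mathrm{Sine}_\beta$ be the bulk limit of the Gaussian $\beta$-ensemble, scaled to have intensity $1/\pi$. For $\alpha>-1$ let $\mathrm{Bessel}_{\beta,\alpha}$ be the limit, as $N\to\infty$, of $N$ points of $(0,\infty)$ with joint density proportional to
\begin{equation}\label{eq:laguerre}
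\prod_k y_k^{\alpha}e^{-\beta y_k^2/(8N)}\prod_{k<l}|y_k^2-y_l^2|^\beta .
\end{equation}
Up to scale these are the square roots of the points of the hard edge process of Ram\'irez and Rider \cite{rr}.

\begin{theorem}\label{thm:main}
Let $X$ be a real Wigner family, let $P$ be as in Notation \ref{not:setting}, and suppose that $0$ is a bulk point. Let
\[
\mathcal E_N=\frac1{\sm}\sum_{\lambda}\delta_{\pi\rho N\lambda/\sm},
\]
where $\lambda$ runs over the eigenvalues of $P(X)$, with multiplicity.
\begin{enumerate}
\item In the classes \textup{A, AI, AII}, $\mathcal E_N$ converges to $\mathrm{Sine}_\beta$.
\item In the other seven classes, let $N\to\infty$ in such a way that $nN/\sm$ has fixed parity $\nu\in\{0,1\}$. Then $\mathcal E_N$ converges to $\nu\delta_0+\sum_k(\delta_{y_k}+\delta_{-y_k})$, where $(y_k)$ is $\mathrm{Bessel}_{\beta,\alpha}$ and
\[
\alpha=\frac\beta2\Big(1-\frac{\ssc}{\sm}\Big)+\beta\nu .
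\]
\end{enumerate}
The convergence is in distribution, for the vague topology. The value $\nu=1$ occurs only in the classes \textup{D} and \textup{DIII}.
\end{theorem}

\begin{corollary}\label{cor:scalar}
\textup{(a)} Let $p\in\cP$ be self-adjoint. Theorem \ref{thm:main} gives the local statistics of $p(X)$ at every bulk point $E$ for which $p-E$ is irreducible. If $p$ is not of the form $h(f)$ with $f\in\cP$ and $h$ a polynomial in one variable of degree at least $2$, this includes all but finitely many points of the support of $\mu$.

\textup{(b)} In the chiral case let $\sigma_{\min}$ be the least singular value of $q(X)$. For $y>0$ the probability that $\pi\rho N\sigma_{\min}>y$ converges to $e^{-y^2/4}$ in class \textup{AIII}, to $e^{-y^2/8}$ in class \textup{CI}, and to $e^{-y^2/8-y/2}$ in class \textup{BDI}.
\end{corollary}

\begin{proof}
For (a) apply Proposition \ref{prop:lin} to $p-E$. For $p$ as in the second sentence, Vol\v ci\v c \cite[Theorem 3.2]{vol} proved that $p-E$ is irreducible for all but finitely many $E$. The Cauchy transform of $\mu$ is algebraic (Lemma \ref{lem:alg}), so all but finitely many points of the support are bulk points. For (b), when $\alpha=1$ a translation of the variables $y_k^2$ in \eqref{eq:laguerre} shows that all points exceed $y$ with probability $e^{-\beta y^2/8}$. The case $(\beta,\alpha)=(1,0)$ is Edelman's law \cite{ed}.
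\end{proof}

\section{The Dyson Equation and its Symmetries}\label{sec:dyson}

Let $L=K_0+\sum_jK_jx_j$ be a Hermitian pencil which linearizes $P$, and let $J$ be the projection onto the coordinates of $P$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
(L-zJ)^{-1}=(0\oplus\hat L^{-1})+v(P-z)^{-1}v^*,\qquad v=\begin{bmatrix}1\\-\hat L^{-1}L_{21}\end{bmatrix}.
\end{equation}
For $z$ in the upper half plane $\bC_+$ put
\[
M_J(z)=(\mathrm{id}\otimes\tau)(L(\fs)-zJ)^{-1},\qquad m(z)=\Tr JM_J(z)=\int\frac{d\mu(x)}{x-z}.
\]
We write $M_I$ for the same function with the identity in place of $J$. Let $\cS[R]=\sum_{j\ge1}K_jRK_j$. We recall from \cite{ht,hrs} that if $\im b>0$ then $(\mathrm{id}\otimes\tau)(L(\fs)-b)^{-1}$ is the only matrix $M$ with $\im M>0$ such that
\begin{equation}\label{eq:mde}
(K_0-b-\cS[M])M=1.
\end{equation}

\begin{lemma}\label{lem:alg}
For $z\in\bC_+$ the matrix $M=M_J(z)$ satisfies \eqref{eq:mde} with $b=zJ$, and the map $R\mapsto M^{-1}R-\cS[R]M$ is invertible. The entries of $M_J$ are algebraic functions of $z$.
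\end{lemma}

\begin{proof}
By \eqref{eq:schur}, $L(\fs)-b$ is invertible for $b$ near $zJ$, and \eqref{eq:mde} holds there by analytic continuation. Differentiating it in an arbitrary direction of $b$ shows that the map is onto. So $M_J$ is a non-degenerate solution of a polynomial system over $\bC(z)$, and is therefore algebraic.
\end{proof}

By a \textit{solution for} $L$ we shall mean a matrix $M$ with $M^{-1}=K_0-\cS[M]$ whose imaginary part $V$ is positive or negative definite. Whether or not $V$ is definite, taking imaginary parts in this equation gives
\begin{equation}\label{eq:im}
V=M\cS[V]M^*=M^*\cS[V]M .
\end{equation}

\begin{lemma}\label{lem:fixed}
Let $M$ and $M'$ be solutions for Hermitian pencils $L$ and $L'$, and suppose that $R=M\big(\sum_{j\ge1}K_jRK_j'\big)M'^*$. Put $S=R(\im M')^{-1}$ and $\tilde S=M^{-1}SM'$. Then $LS=\tilde SL'$.
\end{lemma}

\begin{proof}
Let $T_j=MK_j$ and $T_j'=M'K_j'$. Choose signs so that $V'=\pm\im M'$ and $W=\pm\cS[\im M]$ are positive definite. By \eqref{eq:im} we have $\sum T_j'V'T_j'^*=V'$ and $\sum T_j^*WT_j=W$, and by hypothesis $\sum T_jSV'T_j'^*=SV'$. Expanding, we find
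\[
\sum_j\Tr\big[W(T_jS-ST_j')V'(T_jS-ST_j')^*\big]=0 .
\]
So $T_jS=ST_j'$, that is, $K_jS=\tilde SK_j'$ for $j\ge1$. Finally
\[
K_0S=M^{-1}S+\sum K_jT_jS=\tilde SM'^{-1}+\sum\tilde SK_j'T_j'=\tilde SK_0'.\qedhere
\]
\end{proof}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:bulk}
As $z\to0$ in $\bC_+$, $M_J(z)$ converges to a solution $M$ with $V=\im M>0$, and $\pi\rho=\Tr JV$. In the chiral case $\Gamma M\Gamma=-M^*$ and $\Tr\Gamma JV=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:schur} and traciality, $\im m\le\Tr\im M_J\le\|v(\fs)\|^2\im m$. So $\Tr\im M_J(i\eta)$ stays between positive constants as $\eta\to0$. For a vector $u$, the function $u^*M_J(z)u$ has non-negative imaginary part and has a Puiseux expansion at $0$. Suppose that the leading term is $cz^{-\gamma}$ with $\gamma>0$. Then $\im(ce^{-i\gamma t})\ge0$ for $0<t<\pi$, which forces strict inequality at $t=\pi/2$. This contradicts boundedness on the imaginary axis. So the limit $M$ exists and satisfies $M^{-1}=K_0-\cS[M]$, and $\pi\rho=\Tr JV>0$.

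Let $U=\ran V$. By \eqref{eq:im}, $\sum_{j\ge1}K_jU=\ran\cS[V]=M^{-1}U$. Hence also $K_0U\subseteq M^{-1}U+\sum K_jMK_jU\subseteq M^{-1}U$, and so $\dim LU\le\dim U$. In the plain case this gives $U=\bC^n$. In the chiral case $\Gamma(L-i\eta J)\Gamma=-(L-i\eta J)^*$, so $\Gamma M\Gamma=-M^*$ and $V$ is block diagonal. Also $\Tr\Gamma JV=0$, because $q(\fs)q(\fs)^*$ and $q(\fs)^*q(\fs)$ have the same law. Thus $U=U_1\oplus U_2$ with both summands non-zero, and the irreducibility of $Y$ and $Y^*$ gives $U=\bC^n$.
\end{proof}

\begin{notation}\label{not:gauge}
From now on we replace $L$, $J$, and $M_J$ by $V^{1/2}LV^{1/2}$, $V^{1/2}JV^{1/2}$, and $V^{-1/2}M_JV^{-1/2}$. This preserves the chiral form. It does not change $\st$ or $\ssc$, since $S\bar S$ is replaced by a similar matrix. Now $M=A+i$ with $A=A^*$, and with $W=(1+A^2)^{-1}$ we have
\begin{equation}\label{eq:gauge}
\cS[1]=W,\qquad K_0-\cS[A]=AW,\qquad\Tr J=\pi\rho,\qquad\Tr\Gamma J=0 .
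\end{equation}
In the chiral case $D_r=\diag(r,1/r)$ for $r>0$, and in the plain case $D_r=1$.
\end{notation}

\begin{proposition}\label{prop:sym}\
\begin{enumerate}
\item For $M_1,M_2\in\{M,M^*\}$, every fixed point of $R\mapsto M_1\cS[R]M_2$ lies in the span of $1$ and $\Gamma$. It is a multiple of $\Gamma$ if $(M_1,M_2)=(M,M)$, and of $1$ if $(M_1,M_2)=(M,M^*)$.
\item Let $M'$ be a solution for $L$ with $\im M'>0$, and with $\Gamma M'\Gamma=-M'^*$ in the chiral case. Then $M'=D_rMD_r$ for some $r$. Moreover $M_I(i\eta)\to M$ as $\eta\to0$.
\item If $S^*LS=\sigma\bar L$ with $\sigma=\pm1$ has an invertible solution $S$, then it has a unitary one. For this one $S\bar AS^*=\sigma A$ and $S\bar S=\pm1$, and this sign is that of $\Tr S\bar S$ for every solution.
\item If $\st=\ssc=0$, there is no non-zero morphism from $\bar L$ to $L$.
\item In the plain case $\st\ssc=0$. In the chiral case $\st$ and $\ssc$ are both zero or both non-zero.
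\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:schur}, the morphisms from $L$ to itself are the pairs $(a+b\Gamma,a-b\Gamma)$ with $a,b\in\bC$. In particular, $Q^*LQ=L$ forces $Q=e^{it}D_r$.

(1) By Lemma \ref{lem:fixed}, $R=a+b\Gamma$ and $M_1(a-b\Gamma)=(a+b\Gamma)M_2^*$. Since $M\Gamma=-\Gamma M^*$ and $M-M^*=2i$, this gives $a=0$ in the first case and $b\Gamma=0$ in the second.

(2) We have $M-M'=M\cS[M-M']M'$. Let $V'=\im M'$. By Lemma \ref{lem:fixed}, applied to $M$ and $M'^*$, we have $M'-M=SV'$ and $M\tilde S=SM'^*$ for a morphism $(S,\tilde S)$. In the plain case $S=\tilde S$ is a scalar, and comparing imaginary parts gives $S=0$. In the chiral case $S=\diag(a_1,a_2)$ and $\tilde S=\diag(a_2,a_1)$. So $M'-M$ is block diagonal, and $M'$ has real part $A$. The diagonal blocks of $M\tilde S=SM'^*$ are $a_2=-a_1V_1'$ and $a_1=-a_2V_2'$. So either $S=0$ or $V'=D_r^2$, and the first claim follows.

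The operator $L(\fs)$ is obtained from $P(\fs)\oplus\hat L(\fs)$ by multiplying on both sides by bounded invertible operators. By the min-max principle, $0$ is a bulk point of $L$ as well. Proposition \ref{prop:bulk}, with $L$ linearizing itself, shows that $M_I(i\eta)$ converges to such an $M'$, with $\Tr\Gamma V'=0$. Hence $M'=M$.

(3) The matrix $\sigma\bar A+i$ is a solution for $\sigma\bar L$, so $S(\sigma\bar A+i)S^*$ is a solution for $L$. In the chiral case $\bar Y$ cannot be equivalent to both $Y$ and $Y^*$, so by Lemma \ref{lem:schur} the matrix $S$ is block diagonal or block antidiagonal. Thus (2) applies, and after replacing $S$ by $D_r^{-1}S$ we have $S(\sigma\bar A+i)S^*=A+i$. So $S$ is unitary and $S\bar AS^*=\sigma A$. The unitary $Q=S\bar S$ satisfies $Q^*LQ=L$, so it is a scalar. It is real because $\bar Q=\bar SS=Q$. Any other solution is $e^{it}D_rS$, which changes $S\bar S$ by a positive diagonal factor.

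(4) In the plain case a non-zero morphism $LS=\tilde S\bar L$ is an equivalence. Taking adjoints gives a second one, $L(\tilde S^*)^{-1}=(S^*)^{-1}\bar L$, which is proportional to the first by Lemma \ref{lem:schur}. So $S^*\tilde S$ is a scalar $c$, and $S^*LS=c\bar L$. Here $c$ is real because both pencils are Hermitian, and we can rescale it to $\pm1$. In the chiral case a non-zero morphism makes $\bar Y$ equivalent to $Y$ or to $Y^*$, and either gives $\st\ne0$.

(5) In the plain case $\st\ssc\ne0$ would give $Q^*LQ=-L$ for some $Q$, which is impossible since $Q$ must be a scalar. In the chiral case replacing $S$ by $\Gamma S$ changes $\sigma$ to $-\sigma$.
\end{proof}

\section{Integration by Parts}\label{sec:ibp}

We regard an element $G$ of $M_n(\bC)\otimes M_N(\bC)$ as an $N\times N$ array of blocks $G_{ab}\in M_n(\bC)$. We write $g=N^{-1}\sum_aG_{aa}$, and $\tr$ for the normalized trace on $M_n(\bC)$. Let
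\[
\nabla^j_{ab}=\frac{\partial}{\partial X^j_{ba}}+\epsilon_j\frac{\partial}{\partial X^j_{ab}} .
\]
For $a\ne b$ this is $1$ or $i$ times the derivative in the real coordinate which determines $X^j_{ab}$. For $G=(L(X)-zJ)^{-1}$ we have
\begin{equation}\label{eq:deriv}
\nabla^j_{ab}G_{ce}=-G_{cb}K_jG_{ae}-\epsilon_jG_{ca}K_jG_{be}.
\end{equation}

\begin{lemma}\label{lem:ibp}
Let $f$ be a smooth function of the entries, with derivatives of polynomial growth. Let $\xi=\xi_{ab}$, and let $|\partial^rf|$ be the largest absolute value of an $r$-th derivative in $\xi$, over all the points obtained by replacing $\xi$ by $t\xi$ with $0\le t\le1$. Then
\[
\rE[X^j_{ab}f]=N^{-1}\rE[\nabla^j_{ab}f]+\mathcal R,
\]
where $\mathcal R=0$ for a Gaussian family. In general
\[
|\mathcal R|\le\begin{cases}C\,\rE[(|\xi|^3+|\xi|/N)\,|\partial^2f|]&a\ne b,\\ C\,\rE[(|\xi|^2+1/N)\,|\partial f|]&a=b.\end{cases}
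\]
\end{lemma}

\begin{proof}
The Gaussian case is Stein's identity. In general, expand $f$ and $\nabla^j_{ab}f$ about $\xi=0$ by Taylor's formula, and use the independence of $\xi$ from the other entries.
\end{proof}

The equation $(L(X)-zJ)G=1$ gives
\begin{equation}\label{eq:F}
\cF:=(K_0-zJ-\cS[g])g-1=-\sum_jK_j\Big(\frac1N\sum_{a,b}X^j_{ab}G_{ba}+gK_jg\Big).
\end{equation}
When we apply Lemma \ref{lem:ibp}, the first term of \eqref{eq:deriv} cancels $gK_jg$. So for a scalar function $F$ of the entries,
\begin{equation}\label{eq:sd}
\rE[\cF F]=\frac1{N^2}\sum_{j,a,b}\rE\big[\epsilon_jK_jG_{ba}K_jG_{ba}\,F-K_jG_{ba}\nabla^j_{ab}F\big]+\text{remainder},
\end{equation}
where the remainder is $-N^{-1}$ times the sum of the terms $\mathcal R$ for $f=K_jG_{ba}F$. The first term on the right is the transposed term. It produces both the infinitesimal law and the differences between the ten classes.

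\section{The Real Infinitesimal Law}\label{sec:inf}

Let $L$ be a Hermitian linearization of a self-adjoint $P$, not necessarily irreducible. The operator
\[
\cC(z)=\sum_{j\ge1}\epsilon_j\,M_J(z)K_j\otimes M_J(z)K_j
\]
on $\bC^n\otimes\bC^n$ commutes with the flip $\mathsf F$. Let $\Delta_+(z)$ and $\Delta_-(z)$ be the determinants of $1-\cC(z)$ on the symmetric and on the antisymmetric tensors.

\begin{theorem}\label{thm:inf}
Let $X$ be a Gaussian family. For $z\in\bC_+$,
\begin{equation}\label{eq:inf}
m_1(z):=\lim_{N\to\infty}\big(\rE\Tr(P(X)-z)^{-1}-Nm(z)\big)=-\frac12\frac{d}{dz}\log\frac{\Delta_+(z)}{\Delta_-(z)} .
\end{equation}
The infinitesimal law $\mu'$ of $P$ is a compactly supported signed measure with Cauchy transform $m_1$. Under the hypotheses of Theorem \ref{thm:main}, $\mu'(\{0\})=\ssc/2$.
\end{theorem}

\begin{proof}
Fix $z$ and write $M=M_J(z)$. By \eqref{eq:schur}, $\|G\|$ is at most a polynomial in the $\|X_j\|$, so its moments are bounded in $N$. Thus $\rE g\to M$ by asymptotic freeness, and $\rE\|g-\rE g\|^2=O(N^{-2})$ by the Poincar\'e inequality.

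Let $\Xi$ be a limit point of $N^{-1}\sum_{a,b}\rE\,G_{ba}\otimes G_{ba}$. We tensor the identity $(K_0-zJ)G_{ba}+\sum_{j,c}K_jX^j_{bc}G_{ca}=\delta_{ba}$ with $G_{ba}$, sum over $a$ and $b$, divide by $N$, and integrate by parts. Equation \eqref{eq:deriv} produces four terms. In two of them each entry is $N^{-2}$ times the trace of a product of three bounded $N\times N$ matrices, so these tend to $0$. The other two give
\[
\Big(M^{-1}\otimes1-\sum_j\epsilon_jK_j\otimes MK_j\Big)\Xi=1\otimes M,
\]
that is, $(1-\cC)\Xi=M\otimes M$. As $M$ is invertible, so is $1-\cC$, and $\Xi$ is determined.

By \eqref{eq:sd} with $F=1$ and Lemma \ref{lem:alg}, $N(\rE g-M)$ converges to the solution $M^{(1)}$ of
\[
M^{-1}M^{(1)}-\cS[M^{(1)}]M=Q:=\lim_{N\to\infty}\frac1N\sum_{j,a,b}\epsilon_j\rE\,K_jG_{ba}K_jG_{ba}.
\]
Differentiating \eqref{eq:mde} in $z$ gives $J=M^{-1}\dot MM^{-1}-\cS[\dot M]$. Since $\Tr(UU')=\Tr\mathsf F(U\otimes U')$, we obtain
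\begin{align*}
m_1=\Tr JM^{(1)}=\Tr\dot MQM^{-1}
&=\sum_j\epsilon_j\Tr\big[\mathsf F(\dot MK_j\otimes MK_j)(1-\cC)^{-1}\big]\\
&=\tfrac12\Tr\big[\mathsf F\,\dot\cC(1-\cC)^{-1}\big].
\end{align*}
This is \eqref{eq:inf}. The same identities hold for the formal expansions in $1/z$, whose coefficients are polynomials in $X$. So the expansion of $m_1$ at infinity generates the infinitesimal moments. The functions $\Delta_\pm$ are algebraic and have no zeros in $\bC_+$. They are holomorphic at infinity and real for large real $z$. Hence $m_1$ extends continuously to all but finitely many real points, and at each of these it is a real multiple of a simple pole plus an integrable singularity. By Cauchy's formula it is the transform of a compactly supported signed measure.

It remains to find the atom, which is the limit of $-zm_1(z)$ as $z\to0$. By the Puiseux expansion, this is half the order of vanishing of $\Delta_+/\Delta_-$ at $0$. We use Notation \ref{not:gauge}, which does not change $\Delta_\pm$, and we view $\cC(z)$ as the map $R\mapsto M_J(\sum_j\epsilon_jK_jR\bar K_j)M_J^t$ on matrices.

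If $\st=\ssc=0$, then $\cC(0)$ has no non-zero fixed point, by Lemma \ref{lem:fixed} and Proposition \ref{prop:sym}(4). If $\ssc=0$ and $\st\ne0$, we are in the plain case. With $S$ the unitary for $\sigma=1$ we have $\cC(0)[RS]=M\c S[R]MS$, and again there is none, by Proposition \ref{prop:sym}(1). So the atom is $0$ when $\ssc=0$.

Suppose $\ssc\ne0$, and let $S$ be the unitary for $\sigma=-1$. Put $\tilde M(z)=-SM_J(z)^tS^*$ and $\tilde J=SJ^tS^*$. Then $\tilde M(0)=M^*$, and $\cC(z)[RS]=\Phi_z[R]S$ with $\Phi_z[R]=M_J\cS[R]\tilde M$. The fixed points of $\Phi_0$ are the scalars. The functional $R\mapsto\Tr WR$ is invariant under $\Phi_0$ and does not vanish at $1$, so the eigenvalue $1$ is algebraically simple. Let $\lambda(z)$ be the nearby eigenvalue of $\Phi_z$. The Dyson equations for $M_J$ and $\tilde M$ give
\[
(1-\Phi_z)[M_J-\tilde M]=z\,M_J(J+\tilde J)\tilde M .
\]
Applying the left eigenvector of $\Phi_z$ and letting $z\to0$, we get
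\[
\frac{1-\lambda(z)}{z}\longrightarrow\frac{\Tr(J+\tilde J)}{2i\Tr W}\neq0 .
\]
The corresponding eigenvector of $\cC(0)$ is $S$, and $S^t=\ssc S$. So $\Delta_+/\Delta_-$ vanishes to order $\ssc$.
\end{proof}

\section{Small Examples}\label{sec:examples}

In this section all the variables are symmetric. Nothing here is used later.

\subsection{The commutator}
The polynomial $p=i[x_1,x_2]$ has the linearization
\[
L=\begin{bmatrix}0&x_1&x_2\\x_1&0&-i\\x_2&i&0\end{bmatrix},
\]
and $p-E$ is irreducible for every $E$. The Dyson equation reduces to $1+m^2=-zm(1-m^2)$, so $0$ is a bulk point with $\rho=1/\pi$. With $S=\diag(1,-1,-1)$ we have $S^*LS=-\bar L$. So at $0$ we are in class D, and $\nu$ is the parity of $N$. At a bulk point $E\ne0$ we are in class A. Indeed, an equivalence would make $\det(p(Z)-E)$ and $\det(-p(Z)-E)$ proportional as functions of a pair $Z$ of complex matrices, whereas $p(Z)$ can be any traceless matrix. A short calculation gives
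\[
\frac{\Delta_+}{\Delta_-}=\frac{(1+m^2)(1-4m^2)}{1-m^2}.
\]
The factor $1+m^2$ produces the atom of mass $1/2$ at $0$. Expanding at infinity gives $\mu'(x^2)=2$, which agrees with the value $\rE\Tr p(X)^2=2N+2+O(1/N)$ given by Wick's formula.

\subsection{Hidden symmetries}
Let $q=x_1+ix_2$ and $E>0$. The polynomial $qq^*-E$ has non-real coefficients. However, its linearization $L=\left[\begin{smallmatrix}-E&q\\q^*&-1\end{smallmatrix}\right]$ satisfies $S^*LS=\bar L$ with $S=\left[\begin{smallmatrix}0&E^{-1/2}\\E^{1/2}&0\end{smallmatrix}\right]$, so it is in class AI.

Now let $q=[x_1,x_2]+i[x_3,x_4]$ and $p=qq^*$. If $p$ were composite, the tensor $q\otimes q^*$ would be a tensor square, and $q^*$ would be proportional to $q$. It is not, so Corollary \ref{cor:scalar} applies at all but finitely many points of the support. The matrix $q(X)$ is complex antisymmetric, so the non-zero eigenvalues of $p(X)$ have even multiplicity. Among the five plain classes only AII allows this in the limit. Thus $p(X)$ has GSE statistics.

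\section{The Proof of Theorem \ref{thm:main}: Outline}\label{sec:outline}

We use Notation \ref{not:gauge}. Most of the work is done with the Hermitian matrix $H=L(X)$, with eigenvalues $\lambda_k$, and its ordinary resolvent $G(z)=(H-z)^{-1}$. A matrix $B\in M_n(\bC)$ also stands for $B\otimes1$. Let
\[
\Pi B=\tr(B)+\tr(\Gamma B)\Gamma,\qquad\Lambda=(1+N|H|)^{-1/2}.
\]
We write $\xi\prec\zeta$ if, for all $\varepsilon,D>0$, the probability that $|\xi|>N^\varepsilon\zeta$ is $O(N^{-D})$, uniformly in the parameters. All the quantities to which this is applied have moments bounded by powers of $N$, so such bounds may be integrated.

The first step says that the eigenvectors of $H$ near $0$ cannot distinguish $B$ from $\Pi B$.

\begin{proposition}\label{prop:first}
We have $\Tr\Lambda^2\prec1$. If $\Pi B=0$ then $\rE\|\Lambda B\Lambda\|_\HS^2\prec N^{-1/16}$. If $\st=\ssc=0$, then $\rE\|\Lambda B\bar\Lambda\|^2_\HS\prec N^{-1/16}$ for every $B$.
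\end{proposition}

For the second step put $y_k=nN\lambda_k$ and
\[
s(w)=\sum_k\frac1{y_k-w}-\tr A .
\]
In the classes A, AI, AII let $\psi_w(y)=(y-w)^{-1}$, and in the other seven let $\psi_w(y)=(y-w)^{-1}+(y+w)^{-1}$. Let $\cX_w=\sum_k\psi_w(y_k)\,\partial/\partial y_k$. A \textit{test function} is $F=\Phi(s(w_1),\dots,s(w_r))$, where the $w_l$ are not real and $\Phi$ is smooth in the real sense, with all its derivatives of polynomial growth.

\begin{proposition}\label{prop:second}
For every test function, uniformly for $w,w_1,\dots,w_r$ in compact subsets of $\bC\setminus\bR$,
\[
\rE\Big[\Big(1+s(w)^2+\st\,s'(w)+\ssc\,\frac{s(w)}w\Big)F\Big]-(1+|\st|)\,\rE[\cX_wF]\longrightarrow0 .
\]
\end{proposition}

To identify the limit we use the following theorem and its analogue at a hard edge.

\begin{theorem}[{Bourgade and Huang \cite[\S1.1]{bh}}]\label{thm:bh}
Let $\beta>0$ be rational. For each $N$ let $s(w)=\sum_k(y_k-w)^{-1}+c$, where $c$ is real and $(y_k)$ is a random finite configuration of real points such that $s(w)$ has all moments. Suppose that with $\psi_w(y)=(y-w)^{-1}$, and for all $F=s(w_1)\cdots s(w_r)$ with $r\ge0$,
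\[
\rE\Big[\Big(1+s(w)^2+\Big(\frac2\beta-1\Big)s'(w)\Big)F\Big]-\frac2\beta\rE[\cX_wF]\longrightarrow0
\]
uniformly on compact subsets of $\bC\setminus\bR$. Then $(y_k)$ converges to $\mathrm{Sine}_\beta$.
\end{theorem}

\begin{proposition}\label{prop:third}
Let $\beta>0$ and $\alpha>-1$. For each $N$ let $(y_k)$ be a random configuration of a fixed finite number of points of $[0,\infty)$, and let $s(w)=\sum_k2w/(y_k^2-w^2)$. Suppose that with $\psi_w(y)=2y/(y^2-w^2)$, for all test functions and all non-real $w$,
\begin{equation}\label{eq:hard}
\rE\Big[\Big(1+s^2+\Big(\frac2\beta-1\Big)s'+\Big(1-\frac{2\alpha}\beta\Big)\frac sw\Big)F\Big]-\frac2\beta\rE[\cX_wF]\longrightarrow0 .
\end{equation}
Then $(y_k)$ converges to $\mathrm{Bessel}_{\beta,\alpha}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove the theorem with the points $y_k$ in place of the points $\pi\rho N\lambda$. If $\st=-1$, then $S$ followed by complex conjugation is an antiunitary which commutes with $H$ and has square $-1$. So the eigenvalues come in equal pairs. We keep one point from each pair, and divide the points and $w$ by $2$. This leaves $s$ unchanged, divides $s'$ and $s/w$ by $2$, and divides $\cX_w$ by $4$. So in all cases Proposition \ref{prop:second} becomes
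\[
\rE\Big[\Big(1+s^2+\Big(\frac2\beta-1\Big)s'+\frac{\ssc}{\sm}\,\frac sw\Big)F\Big]-\frac2\beta\rE[\cX_wF]\longrightarrow0
\]
for a configuration of $nN/\sm$ points. In the classes A, AI, AII we apply Theorem \ref{thm:bh}.

In the other classes, $\Gamma$ or $S$ shows that the configuration is symmetric about $0$ and that $\tr A=0$. So it consists of pairs $\pm y_k$ with $y_k\ge0$, and $\nu$ further points at $0$. If $\nu=0$ we have \eqref{eq:hard}. Now $n$ is even in the chiral case, and also in class C, where $S\bar S=-1$. In class CII the matrix $S$ is block diagonal, since $\st=\ssc$, and so $4$ divides $n$. Thus $\nu=1$ is possible only in D and DIII, where $\ssc/\sm=2/\beta$. We then substitute $s=s_0-1/w$. The terms in $w^{-2}$ cancel and $\psi_w(0)=0$, so $s_0$ satisfies \eqref{eq:hard} with $1-2\alpha/\beta=\ssc/\sm-2$. In both cases Proposition \ref{prop:third} gives the limit claimed.

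We now pass from $H$ to $P(X)$. Let $c=\tr J=\pi\rho/n$. By \eqref{eq:gauge} we have $\Pi(J-c)=0$. By Proposition \ref{prop:first} there are $\varepsilon_N\to0$ such that, with probability tending to one,
\begin{equation}\label{eq:form}
\pm(J-c)\le\varepsilon_N(1+N|H|).
\end{equation}
For $|x|\le T/N$, the matrix $H-xJ$ then lies between the two matrices $H-cx\pm T\varepsilon_N(N^{-1}+|H|)$, which are functions of $H$. So the number of its negative eigenvalues lies between the two numbers
\[
\#\{k:\lambda_k<cx\pm C_T\varepsilon_N/N\}.
\]
On the other hand, $H-xJ$ is congruent to $(P(X)-x)\oplus\hat L(X)$. So this number is the number of eigenvalues of $P(X)$ below $x$, plus an integer which does not depend on $x$. Thus on bounded sets the points $\pi\rho N\lambda=nNc\lambda$ can be matched with the points $y_k$, with errors tending to $0$. The two processes therefore have the same limit.
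\end{proof}

\begin{remark}\label{rem:remaining}
Suppose that $q$ has an irreducible linearization $Y$ which is equivalent to $Y^*$, and that $0$ is a bulk point of $\left[\begin{smallmatrix}0&q\\q^*&0\end{smallmatrix}\right]$. The morphisms $Y^*S=\tilde SY$ form a line, on which $(S,\tilde S)\mapsto(\tilde S^*,S^*)$ is an antilinear involution. A non-zero fixed point makes $L=S^*Y$ Hermitian. By min-max $0$ is a bulk point of $L$, and we normalize $L$ as above. The singular values of $q(X)$ below $x$ are counted by the inertia of $\left[\begin{smallmatrix}-xJ_1&H\\H&-xJ_2\end{smallmatrix}\right]$, for certain non-zero $J_1,J_2\ge0$. We apply \eqref{eq:form} to each $J_l$, with $c_l=\tr J_l$. The two comparison matrices split into $2\times2$ blocks in an eigenbasis of $H$. So the singular values of order $1/N$ are $|\lambda_k|/\sqrt{c_1c_2}+o(1/N)$, and their limit is obtained by taking absolute values in the limit process of $L$.
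\end{remark}

\section{First Step: Proposition \ref{prop:first}}\label{sec:first}

We need the resolvent only on the imaginary axis. Put $\theta=N\eta$ and $\Upsilon(\eta)=1+\max_{a,b}\|G_{ab}(i\eta)\|$.

\begin{lemma}\label{lem:local}
Uniformly for $1/N\le\eta\le1$, we have $\Upsilon\prec1$ and $\|g(i\eta)-M\|\prec\theta^{-1}+\eta$.
\end{lemma}

\begin{proof}
The identity $GG^*=G^*G=\im G/\eta$ gives
\begin{equation}\label{eq:ward}
\|(G^2)_{ab}\|\le\Upsilon/\eta,\qquad\sum_c\big(\|G_{ac}\|^2+\|G_{ca}\|^2\big)\le C\Upsilon/\eta .
\end{equation}
By the first bound, $\eta\Upsilon(\eta)$ is non-decreasing. So it is enough to consider $\eta\ge N^{-1+\gamma}$, for an arbitrary $\gamma>0$.

Suppose that $\Upsilon(\eta)\prec N^\kappa$, where $\kappa\ge0$ is small compared with $\gamma$. By the resolvent identity and $|\xi_{ab}|\prec N^{-1/2}$, the same bound holds on the segments of Lemma \ref{lem:ibp}. Let $f$ be an entry of the matrix $\cF$ of \eqref{eq:F}, with the identity in place of $J$, and apply \eqref{eq:sd} with $F=f^{k-1}\bar f^k$. In the next estimates we omit factors $N^{C\kappa}$, with $C$ independent of $k$. By \eqref{eq:ward} the transposed term is at most $\theta^{-1}|f|^{2k-1}$. Since $\cF$ is a polynomial in $g$, the derivative $\nabla^j_{ab}f$ is at most $N^{-1}(\|(G^2)_{ab}\|+\|(G^2)_{ba}\|)$. So the second term is at most
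\[
N^{-3}\|G\|_\HS\|G^2\|_\HS|f|^{2k-2}\prec\theta^{-2}|f|^{2k-2}.
\]
The first two derivatives of $f$ are at most $\theta^{-1}$, so the remainder is at most $N^{-1/2}(|f|+\theta^{-1})^{2k-1}$. With $\Psi=N^{C\kappa}(\theta^{-1}+N^{-1/2})$ we have shown that $\rE|f|^{2k}\prec\Psi\,\rE(|f|+\Psi)^{2k-1}$ for every $k$. By the inequalities of H\"older and Markov,
\begin{equation}\label{eq:avg}
\|\cF\|\prec N^{C\kappa}(\theta^{-1}+N^{-1/2}).
\end{equation}

We repeat this with $f$ an entry of
\[
\cF_{ab}:=(K_0-i\eta-\cS[g])G_{ab}-\delta_{ab}=-\sum_jK_j\Big(\sum_cX^j_{ac}G_{cb}+gK_jG_{ab}\Big).
\]
Again the last term cancels, and now the derivatives of $f$ are bounded. By \eqref{eq:ward} the transposed term is at most $\theta^{-1}|f|^{2k-1}$, and the term with $\nabla f$ is at most $\theta^{-1/2}|f|^{2k-2}$. The remainder is at most $N^{-1/2}\sum_{r=1}^3(|f|+N^{-1/2})^{2k-r}$. Hence
\begin{equation}\label{eq:entry}
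\|\cF_{ab}\|\prec N^{C\kappa}(\theta^{-1/4}+N^{-1/6}).
\end{equation}

The derivative of $\cF$ in $g$, at $g=M$ and $\eta=0$, is $R\mapsto M^{-1}R-\cS[R]M$. By Proposition \ref{prop:sym}(1) it is injective on the subspace $\tr\Gamma R=0$. The matrix $g-M$ lies in this subspace, because $\Tr\Gamma h(H)=0$ for every function $h$. So there is $r>0$ such that, for small $\eta$, the inequality $\|g-M\|\le r$ implies
\begin{equation}\label{eq:stab}
\|g-M\|\le C(\|\cF\|+\eta),\qquad\|(K_0-i\eta-\cS[g])^{-1}\|\le C .
\end{equation}

By Proposition \ref{prop:sym}(2) we may fix a small $\eta_0$ with $C\eta_0<r/4$ and $\|M_I(i\eta_0)-M\|<r/4$. For $\eta\ge\eta_0$ the lemma is trivial, and \eqref{eq:avg} holds with $\kappa=0$. By compactness and the uniqueness in \eqref{eq:mde}, $\|g(i\eta_0)-M\|\le r/2$ with probability $1-O(N^{-D})$.

Now fix a small $\kappa>0$. Suppose that $\Upsilon\prec1$ at some $\eta$, and that $\|g-M\|\le r/2$ there with probability $1-O(N^{-D})$. Then $\Upsilon\prec N^\kappa$ on $[N^{-\kappa}\eta,\eta]$. As long as we stay above $N^{-1+\gamma}$, the right sides of \eqref{eq:avg} and \eqref{eq:entry} are negative powers of $N$. These bounds hold simultaneously on the interval, by Lipschitz continuity and a union bound. By continuity and \eqref{eq:stab}, $\|g-M\|\le r/2$ on the whole interval. Then \eqref{eq:entry} and \eqref{eq:stab} give $\Upsilon\prec1$ there. A bounded number of such steps reaches $N^{-1+\gamma}$. Finally we use \eqref{eq:avg} with $\kappa=0$ in \eqref{eq:stab}, noting that $N^{-1/2}\le\theta^{-1}+\eta$.
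\end{proof}

In particular the number of $\lambda_k$ in $[-\eta,\eta]$ is $\prec\theta$. A dyadic decomposition gives, for $\eta\ge1/N$,
\begin{equation}\label{eq:count}
\sum_k\frac{\eta}{|\lambda_k-i\eta|}\prec\theta,\qquad\text{and so}\qquad\Tr\Lambda^2\prec1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Let $L'=L$ when $\Pi B=0$, and $L'=\bar L$ for the last claim. The matrix $H'=L'(X)$ is $H$ or $H^t$, so it has the same eigenvalues and obeys the same estimates, with $M$ or $M^t$. Let $B_{kl}$ be the entries of $B$ between orthonormal eigenvectors of $H$ and of $H'$. With $w_k=\eta/|\lambda_k-i\eta|$, put
\[
\cY(\theta)=\sum_{k,l}|B_{kl}|^2w_k^2w_l^2,\qquad\cZ(\theta)=\sum_{k,l}|B_{kl}|^2w_kw_l .
\]
We must bound $\rE\cZ(1)$. By \eqref{eq:count}, $\cY(\theta)\le\cZ(\theta)\prec\theta$. Treating separately the pairs with $|\lambda_k|,|\lambda_l|\le\Theta/N$, we also get
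\begin{equation}\label{eq:ZY}
\cZ(\theta)\prec\cY(\Theta)+\theta^2/\Theta\qquad(1\le\theta\le\Theta).
\end{equation}

Let $G_1=(H-z_1)^{-1}$ and $G_2=(H'-z_2)^{-1}$, with $z_1,z_2\in\{\pm i\eta\}$. Let $M_1$ and $M_2$ be the solutions for $L$ and $L'$ which approximate $g_1$ and $g_2$. Put $T=G_1BG_2$ and $Q=\sum_aT_{aa}$. Then $\cY$ is a linear combination of the four numbers $\eta^2\Tr B^*Q$, and $\eta^4\|T\|_\HS^2=\cY$. By the Cauchy--Schwarz inequality in the eigenbases and \eqref{eq:count}, $\eta^2\|Q\|\prec\sqrt{\theta\cZ}$.

We integrate by parts in the identity
\[
(K_0-z_1)Q+\sum_{j,a,b}K_jX^j_{ab}T_{ba}=NBg_2 .
\]
The first term of \eqref{eq:deriv} contributes $-\cS[g_1]Q-\sum_jK_jQK_j'g_2$. The transposed terms are at most a constant times
\[
N^{-1}\|G_1\|_\HS\|T\|_\HS\prec\eta^{-2}\sqrt{\cZ/\theta}.
\]
By \eqref{eq:ward} the blocks of $T$ and their derivatives are $\prec1/\eta$, so the remainder is $\prec\sqrt N/\eta$. We replace $g_1$ and $g_2$ by $M_1$ and $M_2$ using Lemma \ref{lem:local}, and multiply by $M_1$. This gives
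\[
\eta^2\Big\|\rE Q-M_1\sum_jK_j(\rE Q)K_j'M_2\Big\|\prec N\eta^2+\sqrt N\eta+\sqrt{\rE\cZ/\theta}.
\]
The functional $R\mapsto\Tr B^*R$ vanishes on the kernel of the linear map on the left. When $L'=L$ this is Proposition \ref{prop:sym}(1). When $L'=\bar L$ the kernel is zero, by Lemma \ref{lem:fixed} and Proposition \ref{prop:sym}(4). So $\eta^2|\Tr B^*\rE Q|$ obeys the same bound, and
\begin{equation}\label{eq:YZ}
\rE\cY(\theta)\prec N^{-1/4}+\sqrt{\rE\cZ(\theta)/\theta}\qquad(1\le\theta\le N^{1/4}).
\end{equation}
Starting from $\cZ(\theta)\prec\theta$, we use \eqref{eq:YZ} and \eqref{eq:ZY} in turn, and obtain
\begin{gather*}
\rE\cY(N^{1/4})\prec1,\qquad\rE\cZ(N^{1/8})\prec1,\\
\rE\cY(N^{1/8})\prec N^{-1/16},\qquad\rE\cZ(1)\prec N^{-1/16}.\qedhere
\end{gather*}
\end{proof}

\section{Second Step: Proposition \ref{prop:second}}\label{sec:second}

Let $z=w/(nN)$ and $z'=w'/(nN)$, with $w$ and $w'$ in a compact subset of $\bC\setminus\bR$, and write $G=G(z)$ and $G'=G(z')$. We write $\approx$ for equality up to an error whose $L^2$ norm is $O(N^{-\delta})$ for some $\delta>0$. Such errors may be multiplied by quantities which are $\prec1$.

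By Lemma \ref{lem:local} at $\eta=1/N$, the resolvent identity, and \eqref{eq:ward}, we have $\|G_{ab}\|\prec1$ and $\|(G^2)_{ab}\|\prec N$. As $s(w)=\tr g(z)-\tr A$, every test function is $\prec1$, and so are its derivatives in the entries. Thus the remainder in \eqref{eq:sd} is $\prec N^{-1/2}$. We take the normalized trace of \eqref{eq:sd} and evaluate the three terms. Put $\omega=\tr W=\sum_j\tr K_j^2$.

We have $G'^r=N^r\Lambda U\Lambda$ with $U$ bounded, and $\|\Lambda B\Lambda\|_\HS\prec1$ for every $B$. So Proposition \ref{prop:first} gives, for $r=1,2$ and $B,C\in M_n(\bC)$,
\begin{equation}\label{eq:rule}
N^{-r-1}\Tr(BGCG'^r)\approx N^{-r-1}\Tr\big((\Pi B)G(\Pi C)G'^r\big).
\end{equation}
On the right side the terms with exactly one $\Gamma$ vanish, and in the chiral case $\Gamma G(z)\Gamma=-G(-z)$. If $\st=\ssc=0$ we also have
\begin{equation}\label{eq:rule2}
N^{-r-1}\Tr(BG^tCG'^r)\approx0 .
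\end{equation}
Otherwise we fix a unitary $S$ as in Proposition \ref{prop:sym}(3), taking $\sigma=1$ in the chiral case. Then
\begin{equation}\label{eq:transpose}
G(z)^t=\sigma S^*G(\sigma z)S,\qquad\epsilon_jK_j^t=\sigma S^*K_jS .
\end{equation}
Below, $e_{uv}$ are the matrix units of $M_n(\bC)$.

\subsection{The left side}
Let $\Pi B=0$ and $\eta=N^{-1+1/32}$. By \eqref{eq:count} the matrix $N^{-1}\Lambda^{-2}(G(z)-G(i\eta))$ has Hilbert--Schmidt norm $\prec N^{1/64}$. Hence
\[
|\tr B(g(z)-g(i\eta))|\prec N^{1/64}\|\Lambda B\Lambda\|_\HS\approx0,
\]
and $\tr Bg(z)\approx\tr BA$ by Lemma \ref{lem:local}. Since $\tr\Gamma g=\tr\Gamma A=0$, it follows that $g(z)\approx A+s(w)$. By \eqref{eq:gauge},
\begin{equation}\label{eq:left}
\tr\cF\approx\tr\big(W(A-s)(A+s)-1\big)=-\omega(1+s^2).
\end{equation}

\subsection{The transposed term}
We claim that
\begin{equation}\label{eq:self}
\frac1{N^2}\sum_{j,a,b}\epsilon_j\tr(K_jG_{ba}K_jG_{ba})\approx\omega\Big(\st\,s'(w)+\ssc\,\frac{s(w)}w\Big).
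\end{equation}
We use the identity $\Tr(UU'^t)=\sum_{u,v}\Tr(e_{uv}Ue_{uv}U')$ and the relation $(G_{ba})^t=(G^t)_{ab}$. If $\st=\ssc=0$, these write the left side as a finite sum of terms \eqref{eq:rule2}. Otherwise \eqref{eq:transpose} gives $\epsilon_jK_jG_{ba}=(S^*G(\sigma z)_{ab}K_jS)^t$, and the left side equals
\[
\frac1{nN^2}\sum_{j,u,v}\Tr\big(K_jSe_{uv}K_j\,G(z)\,e_{uv}S^*\,G(\sigma z)\big).
\]
Now we apply \eqref{eq:rule}. We have
\[
\sum_{u,v}\tr(K_jSe_{uv}K_j)\tr(e_{uv}S^*)=n^{-1}\tr(K_j^2S\bar S),
\]
and $S\bar S$ equals $\st$ or $\ssc$. So the scalar parts contribute $\omega\,S\bar S\,(nN)^{-2}\Tr G(z)G(\sigma z)$. For $\sigma=1$ this is $\omega\st s'$. For $\sigma=-1$ it is $\omega\ssc s/w$, by the symmetry of the spectrum. In the chiral case $K_j\Gamma=-\Gamma K_j$, and so
\[
\sum_{u,v}\tr(\Gamma K_jSe_{uv}K_j)\tr(\Gamma e_{uv}S^*)=-n^{-1}\tr(K_j^2\,\Gamma S\,\overline{\Gamma S})=-n^{-1}\ssc\tr K_j^2 .
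\]
This multiplies $\Tr\Gamma G\Gamma G=-\Tr G(-z)G(z)$, and supplies the term $\omega\ssc s/w$. This proves \eqref{eq:self}.

\subsection{The derivative term}
We have
\[
\nabla^j_{ab}s(w')=-\frac1{nN}\Big(\Tr K_j(G'^2)_{ab}+\epsilon_j\Tr K_j(G'^2)_{ba}\Big).
\]
Put $\mathcal D(w)=\sum_k(y_k-w)^{-1}(y_k-w')^{-2}=(nN)^{-3}\Tr GG'^2$. The first of the two summands contributes to $N^{-2}\sum_{j,a,b}\tr(K_jG_{ba})\nabla^j_{ab}s(w')$ the amount
\[
-\frac1{n^2N^3}\sum_{j,u,v}\Tr(e_{uv}K_jG\,e_{vu}K_jG'^2).
\]
Here $\sum_{u,v}\tr(e_{uv}K_j)\tr(e_{vu}K_j)=n^{-1}\tr K_j^2$, and in the chiral case inserting $\Gamma$ in both factors changes the sign. By \eqref{eq:rule} the amount is $\approx-\omega\mathcal D(w)$ in the plain case, and $\approx-\omega(\mathcal D(w)+\mathcal D(-w))$ in the chiral case.

The second summand contributes $\approx0$ if $\st=\ssc=0$, by \eqref{eq:rule2}. Otherwise \eqref{eq:transpose} gives $\epsilon_j\Tr K_jG(z)_{ba}=\Tr K_jG(\sigma z)_{ab}$. So it contributes the same as the first, with $w$ replaced by $\sigma w$. Now $\cX_ws(w')$ is $-\mathcal D(w)$ in the classes A, AI, AII, and is $-\mathcal D(w)-\mathcal D(-w)$ in the others. So in every class the two contributions add up to $\omega(1+|\st|)\cX_ws(w')$. Since $\overline{s(w')}=s(\overline{w'})$, the chain rule gives
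\begin{equation}\label{eq:der}
\frac1{N^2}\sum_{j,a,b}\tr(K_jG_{ba})\nabla^j_{ab}F\approx\omega(1+|\st|)\cX_wF .
\end{equation}
Putting \eqref{eq:left}, \eqref{eq:self}, and \eqref{eq:der} into \eqref{eq:sd} proves Proposition \ref{prop:second}.\qed

\section{Third Step: Proposition \ref{prop:third}}\label{sec:third}

We shall show that every subsequential limit has explicit conditional laws, and that these determine it. For $\mathrm{Sine}_\beta$ such conditional laws were obtained in \cite{dhlm}. It is convenient to use the variables $u_k=y_k^2$. Put
\[
b=\frac{\alpha-1}2>-1,\qquad\Sigma(\zeta)=\sum_k\frac1{u_k-\zeta},\qquad\text{so that}\qquad s(w)=2w\Sigma(w^2).
\]
For a function $\phi$ with $\phi(0)=0$, let $\cX_\phi=\sum_k\phi(u_k)\,\partial/\partial u_k$ and
\[
\cA_\phi=\sum_k\Big(\phi'(u_k)+b\frac{\phi(u_k)}{u_k}\Big)+\frac\beta2\sum_{k\ne l}\frac{\phi(u_k)-\phi(u_l)}{u_k-u_l},
\]
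where the quotients are extended by continuity. For $\phi_\zeta(u)=u/(u-\zeta)$ and $\zeta=w^2$ we have
\[
\cX_w=4\cX_{\phi_\zeta},\qquad\cA_{\phi_\zeta}=-\zeta\Sigma'+b\Sigma-\tfrac\beta2\zeta(\Sigma^2-\Sigma').
\]
So \eqref{eq:hard}, multiplied by $-\beta/8$, reads
\begin{equation}\label{eq:hard2}
\rE\big[\cX_{\phi_\zeta}F+(\cA_{\phi_\zeta}-\beta/8)F\big]\longrightarrow0 .
\end{equation}

\subsection{Subsequential limits}
The following a priori bound is obtained as in \cite{bmp}. Let $w=ih$ with $h\ge1$. Then $s$ is $i$ times a positive number, and $Q=1+s^2$ is real. We have $|s'|\le|s|/h$ and $|\cX_ws|\le2|s|/h^2$. So \eqref{eq:hard} with $F=Q^{2k-1}$ gives
\[
\rE Q^{2k}\le C_k\,\rE\big[h^{-1}|s||Q|^{2k-1}+h^{-2}|s|^2Q^{2k-2}\big]+o(1).
\]
Since $|s|^2\le1+|Q|$ and $|s-i|\le|Q|$, Young's inequality gives
\begin{equation}\label{eq:apriori}
\limsup_{N\to\infty}\rE|s(ih)-i|^{2k}\le C_kh^{-2k}.
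\end{equation}
Thus the configurations are tight, and $\Sigma(-1)$ has bounded moments. Also $\sum_{u_k>h^2}u_k^{-1}\le|s(ih)|/h$ is uniformly small for large $h$. So along a convergent subsequence $\Sigma$ converges jointly with the points. The limit satisfies \eqref{eq:apriori}, and satisfies \eqref{eq:hard2} with equality. By the Borel--Cantelli lemma along integer $h$, and monotonicity, $\Sigma(-h^2)\sim1/(2h)$ almost surely. The Hardy--Littlewood Tauberian theorem then shows that, with the points in increasing order,
\begin{equation}\label{eq:growth}
u_k\sim(\pi k)^2\qquad\text{almost surely}.
\end{equation}

For the ensemble \eqref{eq:laguerre}, an integration by parts shows that the left side of \eqref{eq:hard2} equals $(\beta/16N)\,\rE[ws(w)F]$. For large $N$ this term is absorbed in the proof of \eqref{eq:apriori}, and it then tends to $0$. So \eqref{eq:laguerre} satisfies the hypothesis of the proposition. It therefore suffices to prove that any two subsequential limits, of any two such sequences, have the same law.

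\subsection{Local test functions}
Consider such a limit. For $f\in C_c^\infty(\bR)$ the Helffer--Sj\"ostrand formula writes
\[
f(u)=\int\frac{\chi(\zeta)}{u-\zeta}\,d^2\zeta,
\]
where $\chi$ has compact support, has integral $0$, and vanishes to high order on $\bR$. We also have $|\Sigma^{(r)}(\zeta)|\le C|\im\zeta|^{-r-1}\Sigma(-1)$ on the support of $\chi$. So we may integrate \eqref{eq:hard2} against $\chi$, and the constant $\beta/8$ disappears. Approximating the integral by finite sums also allows us to replace the arguments of $F$ by smooth linear statistics. We obtain
\begin{equation}\label{eq:kms}
\rE[\cX_\phi F+\cA_\phi F]=0
\end{equation}
for all $\phi\in C_c^\infty(\bR)$ with $\phi(0)=0$, and all $F=\Phi(\sum_kf_1(u_k),\dots,\sum_kf_r(u_k))$ with $f_l\in C_c^\infty(\bR)$ and $\Phi$ smooth with bounded first derivatives. For $\phi$ supported in a fixed interval, $|\cA_\phi|\le C\|\phi'\|_\infty(1+\Sigma(-1))^2$. This justifies the two limits which follow.

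Take $F=1$ and $\varepsilon\phi(u/\varepsilon)$ in place of $\phi$, with $\phi'(0)=1$, and let $\varepsilon\to0$. If $r$ is the number of points at $0$, we get $\rE[r(1+b)+\frac\beta2r(r-1)]=0$. So $r=0$ almost surely.

Next let $f\in C_c^\infty((0,\infty))$ be real, and take $\phi=f(u)e^{itu}/(it)$ and $F=\sum_kf(u_k)e^{-itu_k}$. Average \eqref{eq:kms} over $t\in[T,2T]$ and let $T\to\infty$. A point $u$ of multiplicity $r$ contributes $-rf(u)^2$ to the first term, and $r(r+\frac\beta2r(r-1))f(u)^2$ to the second. The sum is $r(r-1)(1+\frac\beta2r)f(u)^2$, so almost surely all points are simple.

\subsection{Conditional laws}
For $v=(v_l)_{l>K}$ put
\[
\varrho(u\mid v)=\prod_{k\le K}u_k^b\prod_{k<l\le K}(u_l-u_k)^\beta\prod_{k\le K<l}\Big(1-\frac{u_k}{v_l}\Big)^\beta
\]
on the set $0<u_1<\dots<u_K<v_{K+1}$, and let it be zero elsewhere. We claim that, given $(u_l)_{l>K}=v$, the first $K$ points have density proportional to $\varrho(\cdot\mid v)$.

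Fix $R$ which is almost surely not a point, and let $\phi$ be supported in $(0,R)$. The field $\cX_\phi$ annihilates the linear statistic of any function which is constant on $(0,R)$. So by a monotone class argument, \eqref{eq:kms} still holds after conditioning on the points beyond $R$ and on the number $K$ of points in $(0,R)$. Using countable dense families of $\phi$ and $F$, it holds for almost every conditional law $\varpi$.

Given a point of the simplex $0<u_1<\dots<u_K<R$, choose bump functions $f_k$ with small disjoint supports, equal to $1$ near its coordinates. A smooth function $F$ supported near this point can be written in terms of the linear statistics of $f_k(u)$ and $uf_k(u)$. With $\phi=f_k$, equation \eqref{eq:kms} becomes
\[
\int\big(\partial_kF+F\,\partial_k\log\varrho\big)\,d\varpi=0 .
\]
So the distribution $\varpi/\varrho$ has zero gradient on the simplex, and is constant. Conditioning further and letting $R\to\infty$ proves the claim.

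\subsection{Uniqueness}
The conditional laws have two properties. First, multiplying $v$ by $t>0$ multiplies the first $K$ points by $t$. Second, they increase with $v$. Indeed, the function $(y-x)_+^\beta$ is log-supermodular. So for $v\le v'$ coordinatewise,
\[
\varrho(u\wedge u'\mid v)\,\varrho(u\vee u'\mid v')\ge\varrho(u\mid v)\,\varrho(u'\mid v').
\]
By the Holley--Preston theorem \cite{pre}, this inequality implies that the second law stochastically dominates the first.

Let $(u_k)$ and $(u_k')$ be independent samples of two subsequential limits, and let $t>1$. By \eqref{eq:growth}, the probability that $u_l\le tu_l'$ for all $l>K$ tends to $1$ as $K\to\infty$. Let $f$ be a bounded, continuous, increasing function of finitely many coordinates. Conditioning on the points after the $K$-th, and using the two properties, we get $\rE f(u)\le\rE f(tu')$. Letting $t\to1$ and exchanging the roles of the two processes gives $\rE f(u)=\rE f(u')$. Such functions determine the law. This proves Proposition \ref{prop:third}, and with it Theorem \ref{thm:main}.\qed

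\end{document}
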